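\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{propo}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{PB}{Poincar\'e--Bendixson Theorem}
\newtheorem*{WL}{Walsh--Lebesgue Theorem}
\newtheorem*{CM}{Circle Map Theorem}
\theoremstyle{remark}
\newtheorem{defi}{Definition}

\title[A Poincar\'e--Bendixson theorem for neutral germs]
{A Poincar\'e--Bendixson theorem for neutral germs and the eigenvalues
of finite orbits diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe all orbits that remain near an irrationally neutral fixed point
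of a holomorphic germ in one variable, with no arithmetic hypothesis. Such an
orbit is recurrent or converges to an attracting or parabolic cycle. In the
recurrent case its closure is uniformly rigid and uniquely ergodic. Its
rotation number is rational unless it lies in a hedgehog. We also prove
P\'erez-Marco's conjecture that the boundary of every hedgehog is uniquely
ergodic. As an application we determine, in every dimension, which numbers
are eigenvalues of local biholomorphisms with finite orbits. In dimension two
they are exactly the points of the unit circle that are not Bruno numbers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Diff(\C^n,0)$ be the group of germs of biholomorphism fixing the origin.
Take $F\in\Diff(\C^n,0)$ and a neighborhood $A$ of $0$ on which $F$ and
$F^{-1}$ are defined. The \emph{positive orbit of $p$ in $A$} consists of the
points $p,F(p),F^2(p),\dots$ that precede the first exit from $A$. The
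\emph{negative orbit} is defined in the same way with $F^{-1}$.

\begin{defi}
The germ $F$ has \emph{finite orbits} if, for some such $A$, all positive and
negative orbits in $A$ are finite sets.
\end{defi}

These germs arise as holonomy maps of foliations with closed leaves. In
dimension one they have finite order, by a theorem of Mattei and Moussu
\cite{MM}. Lisboa and Rib\'on \cite{LR} discovered that small divisors enter
in dimension two. Let $\lambda=e^{2\pi i\alpha}$, where $\alpha$ is irrational
and its convergents have denominators $d_k$. Then $\lambda$ is a \emph{Bruno
number} if $\sum d_k^{-1}\log d_{k+1}<\infty$, and a \emph{Cremer number} if
$\liminf|\lambda^m-1|^{1/m}=0$. It is shown in \cite{LR} that every Cremer
number, and no Bruno number, is an eigenvalue of a finite orbits germ of
$(\C^2,0)$. Moreover, a finite orbits germ always has an eigenvalue that is a
root of unity (\cite{LR} for $n=2$, Rib\'on \cite{R} for all $n$). The gap
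between the two arithmetic conditions raises the first of the following
problems, and the first leads to the second.
\begin{enumerate}
\item Which numbers are eigenvalues of finite orbits germs?
\item What can an orbit do if it stays forever near an irrationally neutral
fixed point in dimension one?
\end{enumerate}
We answer both. Let $E_n$ be the set of all eigenvalues of the linear parts of
finite orbits germs of $(\C^n,0)$. Thus $E_1$ is the set of roots of unity.

\begin{theorem}\label{t:eigen}
The set $E_2$ consists of the points of the unit circle that are not Bruno
numbers. For $n\ge3$, the set $E_n$ is the whole unit circle.
\end{theorem}

The examples in dimension two have a canonical form. We call
$f\in\Diff(\C,0)$ \emph{irrationally neutral} if
$f'(0)=\lambda=e^{2\pi i\alpha}$ with $\alpha\in\R\setminus\Q$. For such a
germ we put
\[ a_f(z)=\log\frac{f(z)}{\lambda z},\qquad a_f(0)=0 . \]

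\begin{theorem}\label{t:lift}
Let $f$ be irrationally neutral. The germ $(x,y)\mapsto(f(x),y+a_f(x))$ has
finite orbits if and only if $f$ is not analytically linearizable. More
generally, if none of $\lambda_1,\dots,\lambda_n\in S^1$ is a Bruno number,
some finite orbits germ of $(\C^{n+1},0)$ has eigenvalues
$\lambda_1,\dots,\lambda_n,1$.
\end{theorem}

By the theorems of Bruno and Yoccoz \cite{Y}, the irrationally neutral germ
$\lambda x(1+x)$ is linearizable exactly when $\lambda$ is a Bruno number.
Replace $y$ by $e^y-1$ in Theorem \ref{t:lift}. We find that, for
$\lambda\in S^1$ not a root of unity, the quadratic map
\[ (x,y)\mapsto(\lambda x+\lambda x^2,\ y+x+xy) \]
has finite orbits at the origin if and only if $\lambda$ is not a Bruno
number. We do not classify all the matrices that occur as linear parts.

Theorem \ref{t:lift} requires control of \emph{every} orbit of $f$ that stays
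near $0$, which brings us to problem (2). P\'erez-Marco \cite{PM1} showed
that $f$ always has invariant continua through the origin.

\begin{defi}
A \emph{hedgehog} of an irrationally neutral germ $f$ is a compact connected
set $K\supsetneq\{0\}$ with connected complement, such that $f$ is holomorphic
and injective near $K$ and $f(K)=K$.
\end{defi}

These are the Siegel compacta of \cite{PM1}; we use the word hedgehog also in
the linearizable case. P\'erez-Marco proved that their points are recurrent,
and that no orbit other than $\{0\}$ converges to $0$ \cite{PM2,PM3}. His
method uniformizes the complement of $K$. It does not describe orbits that
keep away from $K$, and such orbits exist: Yoccoz \cite{Y} found cycles
accumulating at the origin. For polynomials, renormalization gives much finer
information (see \cite{AC,DLZ}), but it relies on their global structure.

Our main result applies to every irrationally neutral germ and every orbit.
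We write $\D_r=\{|z|<r\}$, and $\hat X$ for the union of a compact set
$X\subset\C$ with the bounded components of its complement. The \emph{rotation
number} $\rho(z)$ is the mean number of turns around $0$ per iterate (see
section \ref{ss:rot}).

\begin{PB}
Let $f$ be irrationally neutral with multiplier $e^{2\pi i\alpha}$, and let
$r>0$ be small enough. Suppose that all positive iterates of $z\ne0$ lie in
$\overline\D_r$, and let $X$ be the closure of the positive orbit of $z$. Then
either $z$ is periodic or one of the following holds:
\begin{enumerate}
\item[(a)] the orbit of $z$ converges to an attracting or parabolic cycle;
\item[(b)] $f^{q_n}\to\id$ uniformly on $X$ for some sequence $q_n\to\infty$,
and $X$ carries a unique invariant probability measure.
\end{enumerate}
In all cases $\rho(z)$ exists and is rational or equal to $\alpha$. If it is
rational, $f$ has a periodic point in $\D_{2r}\setminus\{0\}$. If it equals
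$\alpha$, then \emph{(b)} holds and $\hat X$ is a hedgehog with boundary $X$.
\end{PB}

This contains P\'erez-Marco's theorem on convergence to the origin. It also
gives a linearization criterion that involves a single orbit.

\begin{cor}\label{c:one}
Let $f$ and $r$ be as above. If some orbit in $\overline\D_r\setminus\{0\}$
has irrational rotation number and does not accumulate at $0$, then $f$ is
linearizable.
\end{cor}

\begin{cor}\label{c:nocycle}
Suppose that $f$ is irrationally neutral, is not linearizable, and has no
periodic points near $0$ other than $0$. Then every point whose positive orbit
stays near $0$ lies in a hedgehog, and $\delta_0$ is the only invariant
probability measure supported near $0$.
\end{cor}

The Poincar\'e--Bendixson Theorem is local. For hedgehogs of arbitrary size,
unique ergodicity was conjectured by P\'erez-Marco. Avila and Cheraghi
\cite{AC} proved it for quadratic polynomials with rotation number of high
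type. We know of no earlier proof for general germs.

\begin{theorem}\label{t:ue}
Let $K$ be a hedgehog of $f$. The only invariant probability measure on
$\partial K$ is the harmonic measure of $K$ at $0$. If $f$ is not
linearizable, then $\delta_0$ is the only invariant probability measure on $K$.
\end{theorem}

The proof of Theorem \ref{t:ue} uses the quasi-invariant curves of
P\'erez-Marco \cite{PM3}. What we add is that Birkhoff averages are almost
constant on these curves, so that the maximum principle applies.

For the Poincar\'e--Bendixson Theorem we build curves from the orbit itself.
As in real one-dimensional dynamics \cite{dMvS}, we control the distortion of
cross-ratios. On a small disc this distortion is quadratic in the radius, so
along a family of disjoint discs it is bounded by the area. The main
difficulty is that small errors might accumulate over infinitely many returns.
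We exclude this with two contour integrals that are exactly conserved along
the orbit.

Section \ref{s:not} collects notation and known facts. Theorem \ref{t:ue} is
proved in section \ref{s:ue}, and the Poincar\'e--Bendixson Theorem with its
corollaries in section \ref{s:pb}. Section \ref{s:fo} contains the proofs of
Theorems \ref{t:eigen} and \ref{t:lift}.

\section{Notations and first results}\label{s:not}

\subsection{Hulls and harmonic measure}
If $g$ is holomorphic near $\hat E$, the maximum principle gives
$g(\hat E)\subset\widehat{g(E)}$. If $E$ is a compact subset of a simply
connected domain $U$, then $\hat E\subset U$. Induction on $j$ yields the
following lemma.

\begin{lemma}\label{l:hull}
Let $f$ be holomorphic on a simply connected domain $U\subset\C$. Let $E$ be
a compact set with $f^j(E)\subset U$ for $0\le j\le N$. Then, for these $j$,
the iterate $f^j$ is defined near $\hat E$ and
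$f^j(\hat E)\subset\widehat{f^j(E)}\subset U$.
\end{lemma}

\begin{WL}[{see \cite[Chapter II]{G}}]
If $K=\hat K$, every continuous real function on $\partial K$ is a uniform
limit of real parts of polynomials.
\end{WL}

Hence a probability measure on $\partial K$ is determined by the integrals of
polynomials. Suppose $0\in K$. The \emph{harmonic measure of $K$ at $0$} is
the unique probability measure $m$ on $\partial K$ with
$\int\phi\,dm=\phi(0)$ for all polynomials $\phi$. It is $\delta_0$ if
$0\in\partial K$.

We will also use a classical fact. If an irrationally neutral germ $f$ has an
invariant compact set with $0$ in its interior, then $f$ is linearizable.
Indeed, the means $N^{-1}\sum_{j<N}\lambda^{-j}f^j$ form a normal family near
$0$, and any limit linearizes $f$.

\begin{lemma}\label{l:bd}
Let $X$ be the closure of the positive orbit of a recurrent point $z$. Suppose
that $X$ is a compact subset of a disc on which $f$ and $f^{-1}$ are
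holomorphic. Then $f(\hat X)=\hat X$ and $X=\partial\hat X$.
\end{lemma}

\begin{proof}
Recurrence gives $f(X)=X$, and so $f(\hat X)=\hat X$. Thus $\partial\hat X$ is
a non-empty closed invariant subset of $X$, and it suffices to show that it
contains $z$. Otherwise $z$ lies in a component $\Omega$ of the interior of
$\hat X$. This component is bounded and simply connected, and it is periodic
because $z$ is recurrent. The first return map is an automorphism of $\Omega$
with a recurrent point, so it is conjugate to a rotation of the disc. Then $X$
is contained in the interior of $\hat X$, a contradiction.
\end{proof}

\subsection{Rotation numbers}\label{ss:rot}
Let $f$ be irrationally neutral, and suppose that the positive orbit of $z$
stays near $0$. Put $S_N(z)=\sum_{j<N}a_f(f^j(z))$, so that
$f^N(z)=\lambda^Nze^{S_N(z)}$. We define
\[ \rho(z)=\alpha+\lim_{N\to\infty}\frac{\operatorname{Im}S_N(z)}{2\pi N} \]
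when the limit exists. If $z\neq0$ has period $d$, then $d\rho(z)\in\Z$. An
orbit converging to a cycle has the rotation number of that cycle.

\subsection{Hedgehogs and circle maps}
Let $\mathbb H$ be the upper half-plane.

\begin{CM}[P\'erez-Marco \cite{PM1}]
Let $K$ be a hedgehog of $f$, and let $h:\mathbb H/\Z\to\C\setminus K$ be a
conformal isomorphism with $h(i\infty)=\infty$. Then $g=h^{-1}\circ f\circ h$
extends to an analytic diffeomorphism of $\R/\Z$. Its rotation number is
$\pm\alpha$, according to the orientation.
\end{CM}

Let $g$ be an analytic circle diffeomorphism with irrational rotation number,
and suppose $|(\log g')'|\le\tau$. By Denjoy's theorem it is topologically
conjugate to a rotation. Let $\nu$ be its invariant probability measure. Let
$q<Q$ be the denominators of two consecutive convergents of the rotation
number. Let $I(x)$ be the short arc from $x$ to $g^q(x)$, and let $\ell(x)$ be
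its length. We recall three standard facts \cite[Chapter I]{dMvS}.
\begin{enumerate}
\item[(D1)] The arcs $g^j(I(x))=I(g^j(x))$, $0\le j<Q$, have disjoint
interiors.
\item[(D2)] $e^{-\tau}\le(g^q)'\le e^\tau$.
\item[(D3)] $\nu(I(x))>1/(2Q)$, and $\max\ell\to0$ as $q\to\infty$.
\end{enumerate}

\section{Hedgehogs and invariant measures}\label{s:ue}

In this section we prove Theorem \ref{t:ue}. Let $h$ and $g$ be given by the
Circle Map Theorem. Choose $\Delta>0$ and $\tau\ge1$ such that $g$ is
holomorphic with $|(\log g')'|\le\tau$ on $|\operatorname{Im}\zeta|<\Delta$.
We may assume that $f$ is holomorphic and injective on the Jordan domain
$U=K\cup h(\{0<\operatorname{Im}\zeta<\Delta\})$. Put
\[ \epsilon=\frac1{8\tau e^\tau},\qquad \zeta(x)=x+i\epsilon\ell(x),
\qquad x_j=g^j(x). \]
The next lemma is a form of the Denjoy--Yoccoz lemma used in \cite{PM3}.

\begin{lemma}\label{l:dy}
There is $C=C(\tau)$ such that the following holds for large $q$. For
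$0\le j\le Q$, the point $g^j(\zeta(x))$ is defined, lies in $\mathbb H/\Z$,
and is at hyperbolic distance at most $C$ from $\zeta(x_j)$. For $y\in I(x)$,
the hyperbolic distance from $\zeta(y)$ to $\zeta(x)$ is at most $C$.
\end{lemma}

\begin{proof}
By (D1) we have $\sum_{j<Q}\ell(x_j)\le1$. Hence $\log(g^j)'$ oscillates by at
most $\tau$ on $I(x)$ for $j\le Q$, and
\[ e^{-\tau}\ell(x_j)\le(g^j)'(x)\,\ell(x)\le e^\tau\ell(x_j). \]
We show by induction on $j\le Q$ that
$|\log(g^j)'(\xi)-\log(g^j)'(x)|\le1/4$ for $\xi\in[x,\zeta(x)]$. If this
holds for all $k<j$, then
$|g^k(\xi)-x_k|\le2\epsilon e^\tau\ell(x_k)<\Delta$ for these $k$. By the
chain rule, the difference of logarithms at step $j$ is at most
$2\epsilon\tau e^\tau\sum_{k<j}\ell(x_k)\le1/4$, as required. Integration
gives
\[ g^j(\zeta(x))=x_j+i\epsilon\,\ell(x)(g^j)'(x)(1+\vartheta),
\qquad|\vartheta|<1/3, \]
and the first assertion follows.

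If $y\in I(x)$, then $I(y)\subset I(x)\cup I(g^q(x))$ and
$I(x)\subset I(g^{-q}(y))\cup I(y)$. By (D2), the ratios $\ell(y)/\ell(x)$ and
$\ell(x)/\ell(y)$ are at most $1+e^\tau$. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ue}]
Fix a polynomial $\phi$ and put $\psi(x)=\phi(h(\zeta(x)))$. Below, $o(1)$ is
uniform as $q\to\infty$. By Koebe's theorem,
$|h'(\zeta)|\operatorname{Im}\zeta\le4\operatorname{dist}(h(\zeta),K)$ for
small $\operatorname{Im}\zeta$, and the right side tends to $0$ with
$\operatorname{Im}\zeta$. So Lemma \ref{l:dy} implies
\[ \phi\big(f^j(h(\zeta(x)))\big)=\psi(x_j)+o(1)\qquad(0\le j\le Q). \]
It also implies that $\psi$ oscillates by $o(1)$ on each arc $I(x)$. By (D3),
the same is true on each arc of $\nu$-measure at most $3/Q$.

Use $\nu$ as a coordinate on the circle. Then $x_j$ is within $1/Q$ of
$x+jP/Q$ for $j<Q$, where $P/Q$ is the convergent with denominator $Q$.
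Therefore $Q^{-1}\sum_{j<Q}\psi(x_j)=\int\psi\,d\nu+o(1)$. It follows that
\[ A=\frac1Q\sum_{j<Q}\phi\circ f^j \]
is within $o(1)$ of the constant $\int\psi\,d\nu$ on the Jordan curve
$\gamma=h(\zeta(\R/\Z))$. This curve surrounds $K$, and its first $Q$ iterates
lie in $U$. By Lemma \ref{l:hull} and the maximum principle, $A$ is within
$o(1)$ of the same constant on $K$. Since $A(0)=\phi(0)$, we get
$A\to\phi(0)$ uniformly on $K$.

Thus every invariant probability measure $m$ on $K$ satisfies
$\int\phi\,dm=\phi(0)$ for all polynomials $\phi$. If $m$ is carried by
$\partial K$, it is the harmonic measure at $0$.

Suppose that $f$ is not linearizable, so that $0\in\partial K$. By the
Walsh--Lebesgue Theorem and the maximum principle, there is a uniform limit
$\chi$ on $K$ of real parts of polynomials with $\chi=|z|$ on $\partial K$. We
have $\chi\ge|z|$ on $K$, because $|z|$ is subharmonic. Since
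$\int\chi\,dm=\chi(0)=0$, we obtain $m=\delta_0$.
\end{proof}

\section{Poincar\'e--Bendixson Theorem}\label{s:pb}

In this section the constants in $O(\cdot)$ are absolute, and $\eta>0$ is a
fixed constant that is small compared with them.

Replace $f$ by $z\mapsto f(rz)/r$. As $r\to0$, this map tends to the rotation
$\lambda z$ uniformly on compact sets. We may therefore assume that, on
$\D_5$, the maps $f^{\pm1}$ are holomorphic and injective, with
$|f^{\pm1}(z)-\lambda^{\pm1}z|\le\eta^2$ and $|a_f|\le\eta^2$. Fix a
non-periodic point $z_0$ whose iterates $z_j=f^j(z_0)$, $j\ge0$, lie in
$\overline\D_1$. All indices of orbit points are non-negative.

\subsection{Admissible times}
Given $q\ge1$, we write
\[ v=f^q-\id,\qquad v_j=v(z_j)\ne0,\qquad B_j=\{z:|z-z_j|<8|v_j|\}. \]

\begin{defi}
The time $q$ is \emph{admissible} if, for all $i$ and $j$:
\begin{enumerate}
\item[(A1)] $|v_j|\le\eta$, \ $f^k(B_j)\subset\D_2$ for $0\le k\le q$, \ and
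$|v'|\le\eta$ on $B_j$;
\item[(A2)] $|z_j-z_i|>|v_i|/2$ whenever $0<|j-i|<q$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{l:start}
If $r$ is small enough, independently of $z_0$, there is an admissible time.
\end{lemma}

\begin{proof}
Let $q$ be the denominator of a convergent of $\alpha$ with
$|\lambda^q-1|<\eta/2$. Then $|\lambda^k-1|\ge|\lambda^q-1|$ for $0<|k|<q$. As
$r\to0$, we have $f^k(z)/z\to\lambda^k$ for $|k|\le q$ and
$(f^q)'\to\lambda^q$, uniformly on $\D_2$. Both conditions follow.
\end{proof}

Let $q$ be admissible. By (A1),
\begin{equation}\label{e:v}
v=v_j(1+O(\eta))\quad\text{on }B_j .
\end{equation}
In particular $v$ has no zero in $B_j$, and so $0\notin B_j$.

A \emph{return} is a pair of indices $i\ne j$ with $|z_j-z_i|\le|v_i|/2$. Let
$Q$ be the least value of $|j-i|$ over all returns, with $Q=\infty$ if there
are none. By (A2) and \eqref{e:v} we have $Q>q$. For any $Q$ consecutive
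indices $j$, the discs with center $z_j$ and radius $|v_j|/4$ are disjoint and
lie in $\D_2$. Comparing areas, we get
\begin{equation}\label{e:area}
\sum_{i\le j<i+Q}|v_j|^2\le64\qquad\text{for all }i .
\end{equation}

\begin{lemma}\label{l:conv}
If $Q=\infty$, the orbit converges to an attracting or parabolic cycle.
\end{lemma}

\begin{proof}
By \eqref{e:area}, $v_j\to0$. So $v$ vanishes on the $\omega$-limit set of
$z_0$. It does not vanish identically near any point of that set, because
$v_j\neq0$. Hence the $\omega$-limit set is finite, and it is a cycle to which
the orbit converges. Let $d$ be its period, which divides $q$, and let
$\kappa$ be its multiplier.

The cycle is not repelling, since $f$ is injective and $z_0$ is not periodic.
Suppose that it is irrationally neutral. Choose $N\geq1$ with
$|\kappa^N-1|<|\kappa^{q/d}-1|/4$. Then
\[ \frac{z_{j+Nd}-z_j}{v_j}\longrightarrow\frac{\kappa^N-1}{\kappa^{q/d}-1}, \]
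so there is a return. This is a contradiction.
\end{proof}

\subsection{M\"obius charts}
From here to the end of section \ref{ss:av} we assume $Q<\infty$.

\begin{lemma}\label{l:chart}
Let $|k-j|\le3Q$. There is a M\"obius map $M_{jk}$ such that, for $|s|\le12$,
the iterate $f^{k-j}$ is defined at $z_j+sv_j$ and
\[ f^{k-j}(z_j+sv_j)=z_k+v_k\big(M_{jk}(s)+O(\eta^2)\big),
\qquad M_{jk}(s)=s+O(\eta). \]
\end{lemma}

\begin{proof}
Let $\psi_j$ be the M\"obius map that sends $0,1,2$ to
$z_j,z_{j+q},z_{j+2q}$. Since $v_{j+q}=v_j(1+O(\eta))$, we have
\begin{equation}\label{e:psi}
\psi_j(t)=z_j+v_j(t+O(\eta))\qquad(|t|\le20).
\end{equation}

First let $k=j\pm1$. Let $M$ be the M\"obius map with the same $2$-jet as
$f^{k-j}$ at $z_j$. On the disc $|z-z_j|\le1$, the function
$M^{-1}\circ f^{k-j}-\id$ is $O(\eta^2)$, and it vanishes to order three at
$z_j$. By the Schwarz lemma it is $O(\eta^2|z-z_j|^3)$. So the map
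$E=\psi_j^{-1}\circ M^{-1}\circ f^{k-j}\circ\psi_j$ satisfies
\[ E(t)=t+O(\eta^2|v_j|^2)\qquad(|t|\le15). \]
The map $\psi_k^{-1}\circ f^{k-j}\circ\psi_j$ fixes $0,1,2$. It equals
$M'\circ E$, where $M'=\psi_k^{-1}\circ M\circ\psi_j$ is a M\"obius map. Thus
$M'$ sends $E(0),E(1),E(2)$ to $0,1,2$, which forces
$M'(t)=t+O(\eta^2|v_j|^2)$ for $|t|\le16$. We conclude that
\[ \psi_k^{-1}\circ f^{k-j}\circ\psi_j(t)=t+O(\eta^2|v_j|^2)
\qquad(|t|\le15). \]

For general $k$ we compose at most $3Q$ such maps. By \eqref{e:area} the
errors add up to $O(\eta^2)$. So a point with $|t|\le14$ never leaves
$|t|\le15$, and $f^{k-j}(\psi_j(t))=\psi_k(t+O(\eta^2))$. By \eqref{e:psi}, we
can take for $M_{jk}$ the map $\psi_k\circ\psi_j^{-1}$, written in the affine
coordinates of the statement.
\end{proof}

\subsection{The next return}
Put $u=f^Q-\id$ and $\beta_j=u(z_j)/v_j$. Suppose that $|\beta_j|\le1$. Then
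\begin{equation}\label{e:beta}
\beta_k=\beta_j+O(\eta)\quad\text{for }|k-j|\le3Q,
\qquad u/v=\beta_j+O(\eta)\quad\text{on }B_j .
\end{equation}
The first estimate is Lemma \ref{l:chart} with $s=\beta_j$. The second is
Lemma \ref{l:chart} with $k=j+Q$, combined with \eqref{e:v}, which gives
$v_{j+Q}=v_j(1+O(\eta))$.

Iterating \eqref{e:beta} would allow $\beta_j$ to drift. To prevent this,
consider the chain of oriented segments
\[ \Gamma_i=\sum_{j=i}^{i+Q-1}[z_j,z_{j+q}]-\sum_{j=i}^{i+q-1}[z_j,z_{j+Q}]. \]
For any sequence $(c_j)$ in an abelian group,
\begin{equation}\label{e:tele}
\sum_{j=i}^{i+Q-1}(c_{j+q}-c_j)=\sum_{j=i}^{i+q-1}(c_{j+Q}-c_j).
\end{equation}
Hence $\Gamma_i$ is a cycle. The difference $\Gamma_{i+1}-\Gamma_i$ is the
closed quadrilateral with successive vertices
$z_i,z_{i+Q},z_{i+Q+q},z_{i+q}$. It lies in $B_i$ if $|\beta_i|\le1$.

\begin{lemma}\label{l:pin}
For every $i$ we have $|\beta_i|\le3/5$ and $\int_{\Gamma_i}dz/v\ne0$.
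\end{lemma}

\begin{proof}
Suppose $|\beta_i|\le3/4$. By \eqref{e:beta}, each segment of $\Gamma_i$ that
starts at $z_j$ lies in $B_j$. By \eqref{e:v} and \eqref{e:beta},
\[ I_i:=\int_{\Gamma_i}\frac{dz}{v}=Q-q\beta_i+O(\eta Q),\qquad
J_i:=\int_{\Gamma_i}\frac{u\,dz}{v^2}=\beta_iI_i+O(\eta Q). \]
As $q<Q$, we get $|I_i|\ge Q/5$, and therefore
\begin{equation}\label{e:ratio}
J_i/I_i=\beta_i+O(\eta).
\end{equation}
Both integrands are holomorphic on $B_i$. So if also $|\beta_{i+1}|\le3/4$,
Cauchy's theorem gives $I_{i+1}=I_i$ and $J_{i+1}=J_i$.

By the definition of $Q$ and \eqref{e:v}, some index $i_0$ satisfies
$|\beta_{i_0}|\le1/2+O(\eta)$. Put $b=J_{i_0}/I_{i_0}$, so that
$|b|\le1/2+O(\eta)$. Assume that $|\beta_i|\le3/5$ and $J_i/I_i=b$, and let
$k=i\pm1$. By \eqref{e:beta}, $|\beta_k|\le3/4$. Hence $J_k/I_k=b$, and
\eqref{e:ratio} gives $|\beta_k|\le|b|+O(\eta)\le3/5$. The lemma follows by
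induction in both directions from $i_0$.
\end{proof}

\begin{propo}\label{p:next}
The time $Q$ is admissible, and $|z_{j+Q}-z_j|\le\frac35|z_{j+q}-z_j|$ for all
$j$.
\end{propo}

\begin{proof}
The inequality is Lemma \ref{l:pin}. Together with the minimality of $Q$, it
gives (A2) for $Q$. Together with Lemma \ref{l:chart}, it gives the first two
parts of (A1). It remains to bound $u'$.

Fix $j$ and use the coordinate $s=(z-z_j)/v_j$. Write $f^q$ as $s+V(s)$ and
$f^Q$ as $s+W(s)$. We have $V(0)=1$ and $|V'|\le\eta$ on $|s|<8$. By Lemma
\ref{l:chart}, on $|s|\le12$ the map $s+W(s)$ is within $O(\eta^2)$ of a
M\"obius map $M(s)=s+\beta_j+O(\eta)$. Every M\"obius map satisfies
$M'''=3(M'')^2/(2M')$. So Cauchy's estimates give, on $|s|\le10$,
\[ W=\beta_j+O(\eta),\qquad W'=O(\eta),\qquad W'''=O(\eta^2). \]
Since $f^q$ and $f^Q$ commute,
\[ W(s+V(s))-W(s)=V(s+W(s))-V(s)\qquad(|s|\le6). \]
The right side has modulus at most $\eta|W(s)|\le\frac35\eta+O(\eta^2)$. As
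$V=1+O(\eta)$, the left side equals
\[ W(s+1)-W(s)+O(\eta^2)=W'(s+\tfrac12)+O(\eta^2). \]
Thus $|W'|\le\frac35\eta+O(\eta^2)\le\eta$ on $|s|\le5$. This disc contains
the disc $|s|<8|\beta_j|$, on which the bound is required.
\end{proof}

\subsection{Averages and winding numbers}\label{ss:av}
By Lemma \ref{l:pin} and the residue theorem, $\Gamma_0$ has non-zero winding
number about some zero of $v$. Here $v$ is holomorphic near the hull of the
support of $\Gamma_0$, by Lemma \ref{l:hull}. Let $w$ be any such zero. It is
a periodic point in $\D_2$. We write $\mu_w$ for the uniform probability
measure on its orbit, and we put $\sigma=\sup_j|v_j|$.

\begin{lemma}\label{l:av}
Let $\phi$ be holomorphic near $\overline\D_2$, with $|\phi'|\le L$ on $\D_2$.
Every invariant probability measure $m$ on the closure $X$ of the orbit
satisfies
\[ \int\phi\,dm=\int\phi\,d\mu_w+O(L\sigma). \]
\end{lemma}

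\begin{proof}
Put $A=Q^{-1}\sum_{k<Q}\phi\circ f^k$. By Lemma \ref{l:chart},
$A=A(z_j)+O(L\sigma)$ on $\overline B_j$. Also
\[ A(z_{j+1})-A(z_j)=\frac{\phi(z_{j+Q})-\phi(z_j)}{Q}=O(L\sigma/Q). \]
So $A=A(z_i)+O(L\sigma)$ on $Y_i=\bigcup_{j=i}^{i+2Q}\overline B_j$. By Lemma
\ref{l:hull} and the maximum principle, the same holds on $\hat Y_i$.

The point $w$ lies in no disc $B_j$. Hence all the cycles $\Gamma_i$ have the
same winding number about $w$, and $w$ lies in the hull of the support of each
of them. For $0\le k<q$, the map $f^k$ sends the support of $\Gamma_i$ into
$Y_i$, by Lemma \ref{l:chart}. Thus $f^k(w)\in\hat Y_i$. Averaging over $k$,
we obtain
\[ \int\phi\,d\mu_w=\int A\,d\mu_w=A(z_i)+O(L\sigma)\qquad\text{for all }i. \]
By continuity $A=\int\phi\,d\mu_w+O(L\sigma)$ on $X$. Now integrate against
$m$.
\end{proof}

Choose logarithms $Z_j$ of $z_j$ with $Z_{j+1}=Z_j+2\pi i\alpha+a_f(z_j)$.

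\begin{lemma}\label{l:wind}
There are integers $p$ and $P$ such that $|Z_{j+q}-Z_j-2\pi ip|\le1/7$ and
$|Z_{j+Q}-Z_j-2\pi iP|\le1/7$ for all $j$. The winding number of $\Gamma_0$
about $0$ is $qP-Qp$.
\end{lemma}

\begin{proof}
There are integers $p_j$ with
\[ Z_{j+q}-Z_j=2\pi ip_j+\int_{[z_j,z_{j+q}]}\frac{dz}z . \]
Since $0\notin B_j$, the integral has modulus at most $1/7$. When $j$
increases by one, the left side changes by $a_f(z_{j+q})-a_f(z_j)=O(\eta^2)$.
So $p_j$ does not depend on $j$. The same argument applies to the admissible
time $Q$. Summing over the segments of $\Gamma_0$ and using \eqref{e:tele}, we
get $\int_{\Gamma_0}dz/z=2\pi i(qP-Qp)$.
\end{proof}

\subsection{Structure of the bounded orbits}

\begin{proof}[Proof of the Poincar\'e--Bendixson Theorem]
The statement is clear for periodic points, so let $z=z_0$ be as above. Start
from the time $q_0$ given by Lemma \ref{l:start}, and apply Proposition
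\ref{p:next} repeatedly. If we reach an admissible time with no return, then
(a) holds by Lemma \ref{l:conv}. The limit cycle is not $\{0\}$, since it is
attracting or parabolic. So $\rho(z)$ is rational, and the proof is complete
in this case.

Otherwise we obtain admissible times $q_0<q_1<\cdots$ with
\[ \sigma_n:=\sup_j|z_{j+q_n}-z_j|\le(3/5)^n\eta . \]
So $f^{q_n}\to\id$ uniformly on $X$, and $z$ is recurrent. Let $\Gamma^{(n)}$
be the cycle $\Gamma_0$ for the pair $(q,Q)=(q_n,q_{n+1})$, and let $w_n$ be a
corresponding periodic point. By Lemma \ref{l:av},
\begin{equation}\label{e:lim}
\int\phi\,dm=\lim_{n\to\infty}\int\phi\,d\mu_{w_n}
\end{equation}
for every invariant probability measure $m$ on $X$ and every $\phi$
holomorphic near $\overline\D_2$. We have $X=\partial\hat X$ by Lemma
\ref{l:bd}. So the Walsh--Lebesgue Theorem shows that $m$ is unique. This
proves (b).

By unique ergodicity, $\rho(z)$ exists and equals
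$\alpha+\frac1{2\pi}\int\operatorname{Im}a_f\,dm$. By Lemma \ref{l:wind},
there are integers $p_n$ with $|\rho(z)-p_n/q_n|\le1/q_n$, and the winding
number of $\Gamma^{(n)}$ about $0$ is $q_np_{n+1}-q_{n+1}p_n$.

Suppose that this winding number is zero for all large $n$. Then $p_n/q_n$ is
eventually constant, so $\rho(z)$ is rational. Moreover $w_n\ne0$ for large
$n$, which provides the required periodic point.

Suppose instead that it is non-zero for infinitely many $n$. For these $n$ we
may take $w_n=0$. Then \eqref{e:lim} gives $\int a_f\,dm=a_f(0)=0$, so
$\rho(z)=\alpha$. It remains to show that $\hat X$ is connected and contains
$0$.

Write $\Gamma^{(n)}$ as a sum of closed polygonal paths. One of them winds
about $0$, and it has a vertex $z_j$ with $j\le2q_{n+1}$. Let $\gamma_n$ be
its image under $f^{2q_{n+1}-j}$. By Lemmas \ref{l:hull} and \ref{l:chart},
the curve $\gamma_n$ lies within $2\sigma_n$ of $X$, and $0\in\hat\gamma_n$.
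It passes through $z_{2q_{n+1}}$, which tends to $z$. A Hausdorff limit of
these curves is a continuum $C\subset X$ with $z\in C$ and $0\in\hat C$. So
$0\in\hat X$, and the component of $\hat X$ that contains $0$ also contains
$z$. This component is closed and invariant. Hence it contains $X$, and so it
equals $\hat X$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:one} and \ref{c:nocycle}]
In Corollary \ref{c:one} the rotation number must be $\alpha$. Hence
$0\in\hat X\setminus X$. So $0$ is an interior point of the invariant compact
set $\hat X$, and $f$ is linearizable.

In Corollary \ref{c:nocycle}, take $r$ so small that $0$ is the only periodic
point in $\D_{2r}$. Every non-zero orbit that stays in $\overline\D_r$ then
has rotation number $\alpha$, and so it lies in a hedgehog. By Theorem
\ref{t:ue}, the averages of any continuous function along it converge to the
value at $0$. By dominated convergence, every invariant probability measure on
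$\overline\D_r$ is $\delta_0$.
\end{proof}

\section{Finite orbits biholomorphisms with prescribed eigenvalues}
\label{s:fo}

\begin{propo}\label{p:prod}
Let $f_1,\dots,f_n$ be non-linearizable irrationally neutral germs with
multipliers $e^{2\pi i\alpha_k}$. Let $c_1,\dots,c_n>0$ be linearly
independent over the field $\Q(\alpha_1,\dots,\alpha_n)$. Then
\[ F(x,y)=\Big(f_1(x_1),\dots,f_n(x_n),\ y+\sum_{k=1}^nc_k\,a_{f_k}(x_k)\Big) \]
has finite orbits.
\end{propo}

\begin{proof}
Since $a_{f^{-1}}=-a_f\circ f^{-1}$, the germ $F^{-1}$ has the same form as
$F$. So it suffices to treat positive orbits. Points with $x=0$ are fixed.
Suppose that the positive orbit of $(x,y)$ stays in a small polydisc, and that
$J=\{k:x_k\ne0\}$ is not empty. Let $S_{k,N}$ be the sum $S_N(x_k)$ for the
germ $f_k$. Then $\sum_{k\in J}c_kS_{k,N}$ is bounded as $N\to\infty$.

Each sequence $\operatorname{Re}S_{k,N}=\log|f_k^N(x_k)/x_k|$ is bounded
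above. As the $c_k$ are positive, each one is also bounded below. So, for
$k\in J$, the orbit of $x_k$ does not accumulate at $0$. By the
Poincar\'e--Bendixson Theorem and Corollary \ref{c:one}, it has a rational
rotation number $\rho_k$. Taking imaginary parts and dividing by $2\pi N$, we
get
\[ \sum_{k\in J}c_k(\rho_k-\alpha_k)=0 . \]
The coefficients $\rho_k-\alpha_k$ are non-zero elements of
$\Q(\alpha_1,\dots,\alpha_n)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lift}]
If $f$ is not linearizable, apply Proposition \ref{p:prod} with $n=1$ and
$c_1=1$. Suppose that $f$ is linearized by $h(x)=xe^{b(x)}$, where $b(0)=0$.
Then $a_f(h(x))=b(\lambda x)-b(x)$. So $(x,y)\mapsto(h(x),y+b(x))$ conjugates
$(\lambda x,y)$ to our germ, which therefore does not have finite orbits.

For the last assertion, consider the $\lambda_k$ that are not roots of unity.
The germs $f_k(x)=\lambda_kx(1+x)$ are not linearizable \cite{Y}, and we apply
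Proposition \ref{p:prod} to them. Suitable $c_k$ exist because the field is
countable. Then we take the direct product with the finite order rotations
given by the remaining $\lambda_k$.
\end{proof}

For higher dimension we use a twisted form of the construction in
\cite[section 5]{LR}.

\begin{lemma}\label{l:twist}
Let $\mu,\nu\in S^1$, where $\mu$ is not a root of unity and $\nu\ne\mu^m$ for
all $m\ge1$. Suppose that $\liminf|\mu^m-\nu|^{1/m}=0$. Then there is an
entire function $b(x)=O(x^2)$ such that, under
$(x,y)\mapsto(\mu x,\nu y+b(x))$, the positive and the negative orbit of every
point with $x\ne0$ are both unbounded.
\end{lemma}

\begin{proof}
Choose $2\le m_1<m_2<\cdots$ such that $\epsilon_j=|\mu^{m_j}-\nu|$ satisfies
$\epsilon_j^{1/m_j}\to0$. Put $b(x)=\sum_j\epsilon_j^{1/2}x^{m_j}$. For
$N\in\Z$, the $N$-th iterate is $(\mu^Nx,\nu^Ny+b_N(x))$, where
\[ b_N(x)=\sum_j\epsilon_j^{1/2}\,
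\frac{\mu^{m_jN}-\nu^N}{\mu^{m_j}-\nu}\,x^{m_j}. \]
Suppose that $x_0\ne0$ and $|b_N(x_0)|\le C$ for all $N\ge0$. We have
$b_N(\mu^kx_0)=b_{N+k}(x_0)-\nu^Nb_k(x_0)$. So $|b_N|\le2C$ on the circle
$|x|=|x_0|$. For each $j$ choose $N\ge0$ with $|\mu^{m_jN}-\nu^N|\ge1$.
Cauchy's estimate gives $|x_0|^{m_j}\le2C\epsilon_j^{1/2}$, which is false for
large $j$. The argument for $N\le0$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:eigen}]
By \cite[sections 2 and 5]{LR}, we have $E_n\subset S^1$, and $E_2$ contains
no Bruno number. With Theorem \ref{t:lift}, this determines $E_2$. Products
with the identity give $E_n\subset E_{n+1}$. So it remains to show that $E_3$
contains any $\mu\in S^1$ that is not a root of unity.

The two conditions $\liminf|\mu^m-\lambda|^{1/m}=0$ and
$\liminf|\lambda^m-1|^{1/m}=0$ define dense $G_\delta$ sets of
$\lambda\in S^1$. Choose $\lambda$ in both sets, neither a root of unity nor a
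power of $\mu$. Let $b$ and $c$ be given by Lemma \ref{l:twist} for the pairs
$(\mu,\lambda)$ and $(\lambda,1)$, and put
\[ F(x_1,x_2,y)=\big(\mu x_1,\ \lambda x_2+b(x_1),\ y+c(x_2)\big). \]
If the positive or the negative orbit of a point is bounded, the lemma gives
first $x_1=0$ and then $x_2=0$. Such a point is fixed. Hence $F$ has finite
orbits, and $\mu\in E_3$.
\end{proof}

\end{document}
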